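# Ulam's conjecture holds for almost every hyperbolic attractor, but not for all

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ulam's method replaces a map by a Markov chain on the cells of a grid. We prove that for almost every $C^r$ map, in the sense of prevalence, the stationary measures of these chains converge to the SRB measure of each hyperbolic attractor. This holds in every dimension, on the standard grid, with no added noise. For finite $r$ the rate is polynomial. A fixed number of samples per cell suffices, and almost every finite-parameter family contains no exceptional map. We also show that exceptions exist: for an explicit real-analytic solenoid, the method fails on all fine dyadic grids.

## 1. Introduction

Let $f$ be a map of $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Cut the torus into $N^d$ congruent cubes $C_i$ and form the stochastic matrix
$$P_{ij}=\frac{\operatorname{Leb}(C_i\cap f^{-1}C_j)}{\operatorname{Leb}(C_i)}.\tag{1.1}$$
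This is the Galerkin, or EDMD, approximation of the Koopman operator for the dictionary of indicator functions. An *Ulam measure* is a stationary probability vector of $P$, spread uniformly within each cube. Ulam [U] conjectured in 1960 that these measures approximate the invariant density of $f$. In its modern form the conjecture says that they converge weakly to the Sinai–Ruelle–Bowen (SRB) measure [BK].

Boullé, Colbrook and Conradie [BCC] classify data-driven approximations of Koopman and Perron–Frobenius operators by the number of successive limits they need, and remove the large-data limit for pseudospectra on reproducing kernel Hilbert spaces. Their first example of a multi-limit method is the Dellnitz–Junge computation of SRB measures. It takes three limits: more data, more cells, and vanishing artificial noise. We show that, for almost every hyperbolic attractor, refining the grid is the only limit needed.

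### Previous results

- **Expanding maps.** Li [Li] proved the conjecture for piecewise expanding interval maps with slopes larger than 2. Blank and Keller [BK] treated weaker expansion, and Ding and Zhou [DZ] treated higher dimensions. See [GLN] for recent work on expanding and noisy systems.
- **Markov partitions.** Froyland [F] proved convergence for Anosov maps of $\mathbb T^2$ when the cells form Markov partitions of the map.
- **Added noise.** Dellnitz and Junge [DJ] add noise, refine the grid, and then remove the noise. For Anosov maps of $\mathbb T^2$, Blank, Keller and Liverani [BKL] tie the noise to the mesh, keeping it much larger than a cell. They show that the unmodified method can have large spurious eigenvalues, and list that method among their open questions.
- **Other bases.** Crimmins and Froyland [CF] prove convergence of Fourier schemes for Anosov maps. They describe the pure Ulam method as non-rigorous in this setting.
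- **A counterexample.** Blank [Bl] disproved the conjecture for a discontinuous interval map.

To my knowledge, for smooth dissipative hyperbolic attractors on the standard grid, neither a general convergence theorem nor a counterexample was known.

### New results

A *trapping region* is a nonempty compact set $K$ with $f(K)\subset\operatorname{int}K$. Its *attractor* is $\Lambda=\bigcap_{n\ge0}f^n(K)$. We call $\Lambda$ a *hyperbolic attractor* if $f$ maps a neighbourhood of $\Lambda$ diffeomorphically onto its image, and $\Lambda$ is transitive and uniformly hyperbolic with $E^u\ne0$. This includes Anosov diffeomorphisms of $\mathbb T^d$. After rescaling and extending the map, it includes hyperbolic attractors in $\mathbb R^d$. For large $N$ the cells contained in $K$ form a closed set of states, so Ulam measures carried by $K$ exist.

A Borel subset of the additive group $C^r(\mathbb T^d,\mathbb T^d)$ is *shy* if some compactly supported probability measure vanishes on all its translates. A property holds for *almost every* map if it holds outside a shy set [Ch, HSY]. Such maps are dense.

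Let $W$ be the Wasserstein-1 distance, and put
$$\mathcal E_\gamma(h)=\begin{cases}h^\gamma,&r<\infty,\\ \exp\big(-(\log 1/h)^\gamma\big),&r=\infty.\end{cases}$$

**Theorem A.** *Let $r\in\{2,3,\dots,\infty\}$, and let $G$ be the random $C^r$ vector field (2.2). For every $f_0\in C^r(\mathbb T^d,\mathbb T^d)$, almost surely, the following holds for every hyperbolic attractor of $f=f_0+G$, with trapping region $K$ and SRB measure $\mu$.*

1. *There are $C,\gamma>0$ such that, for all $N$, every Ulam measure $\mu_N$ of $f$ with $\mu_N(K)=1$ satisfies*
$$W(\mu_N,\mu)\le C\,\mathcal E_\gamma(1/N).$$
2. *There is $m_0$ such that, for each fixed $m\ge m_0$, the same conclusion holds when (1.1) is computed from $m^d$ sample points per cube, namely the centres of its $m^d$ congruent subcubes.*

*In particular, Ulam's conjecture holds for the hyperbolic attractors of almost every $C^r$ map. Moreover:*

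3. *Let $(f_u)_{u\in[0,1]^k}$ be a family of $C^r$ maps that is Lipschitz in $u$ for the $C^1$ distance. Almost surely, conclusion 1 holds for $f_u+G$ for **all** $u$ simultaneously.*

The field $G$ is drawn once and depends neither on $N$ nor on time. It serves only to define "almost every". The measure $\mu$ is the SRB measure of the same deterministic map $f$ that is discretised.

**Theorem B.** *There is an explicit real-analytic map of $\mathbb T^4$ whose global attractor is a hyperbolic Smale–Williams solenoid, with the following property. For every $N=2^k\ge256$, every Ulam measure $\mu_N$ satisfies $W(\mu_N,\mu)\ge1/(16\pi)$, where $\mu$ is the SRB measure.*

Theorem A follows from Theorem C below, which also covers kernel smoothing schemes and does not assume uniform contraction.

### Idea of the proof

The discretisation error has the size of one cell and is correlated with the position. Theorem B shows that expansion can turn this correlation into a macroscopic bias. For a typical map, however, a chain that enters a small region for the first time meets a coefficient of $G$ that it has not yet seen. That coefficient acts as a smooth random kick much larger than a cell. Section 3 makes this precise. Sections 4 and 5 show that, over a long time interval, nearly all visits are first visits.

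Exposing an environment along a path is a standard device for random walks in random media. I also use Lempel–Ziv coding and its relation to recurrence [ZL, OW], a short-return argument in the style of Collet [Co], and Lewowicz's quadratic forms [Le]. The recursion in Section 7 is of the type studied in [CDG].

## 2. A general theorem

We write $|\cdot|$ for the maximum norm and the induced distance on $\mathbb T^d$. Balls $B(x,s)$ are closed, and $\|\varphi\|=\sup|\varphi|+\operatorname{Lip}\varphi$. The constants $C,c>0$ never depend on $N$.

An *$h$-pseudo-orbit* is a sequence with $|x_{k+1}-f(x_k)|\le h$. If $\operatorname{Lip}f\le L$ and $L\ge2$, induction gives
$$|x_{k+i}-f^ix_k|\le L^ih,\qquad |x_{k+i}-x_{k'+i}|\le L^i\big(|x_k-x_{k'}|+2h\big).\tag{2.1}$$

### Schemes

A *scheme* is a sequence of Markov kernels $Q_N$ on $\mathbb T^d$, with mesh sizes $0<h_N\le1/2$, satisfying the following for some $a>0$ and some probability measures $R_N$.

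**(S1)** For all $y$, we have $Q_N(y,B(y,h_N))=1$ and $Q_N(y,\cdot)\le h_N^{-a}R_N$. Also $\sum_Nh_N^a<\infty$.

The scheme is *$\eta$-spreading*, where $0<\eta\le1$, if there are $\kappa,c_*\in(0,1]$ such that:

**(S2)** For all $N$ and $y$ there is $y^*$ with $Q_N(y,B(w,\eta\kappa h_N))\ge c_*$, both for $w=y$ and for all $w\in B(y^*,\kappa h_N)$.

The *discretisation of $f$* is the Markov chain $X_{k+1}\sim Q_N(f(X_k),\cdot)$. Its paths are $h_N$-pseudo-orbits. Here are three examples.

- **Ulam's method.** Let $Q_N(y,\cdot)$ be uniform on the cube containing $y$. The stationary measures are the Ulam measures. Take $h_N=1/N$, $\kappa=1/2$, and let $y^*$ be the centre of the cube. The scheme is $\eta$-spreading for every $\eta$.
- **The sampled method.** Let $Q_N(y,\cdot)$ be uniform on the $m^d$ sample points of that cube. This scheme is $(1/m)$-spreading.
- **Kernel smoothing.** Let $Q_N(y,\cdot)$ be proportional to $\sum_i\mathfrak K((y-x_i)/h_N)\,\delta_{x_i}$. Here $\mathfrak K\ge0$ is continuous, supported in $B(0,1)$ and positive on $B(0,2\kappa)$. If the data points $x_i$ are $\eta\kappa h_N$-dense and $ch_N$-separated, the scheme is $\eta$-spreading with $y^*=y$.

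### Attractors

Let $\Lambda$ be the attractor of a trapping region and $\mu$ an invariant probability measure on $\Lambda$. We use three hypotheses.

**(E) Expanding cone.** There is a continuous family of quadratic forms $V_x$ on $\mathbb R^d$, for $x\in\Lambda$, each taking some positive value, such that
$$V_{f(x)}(Df(x)v)>V_x(v)\qquad\text{whenever }v\ne0\text{ and }V_x(v)\ge0.$$

**(F) Frostman bound.** For some $\alpha>0$, we have $\mu(B(x,s))\le Cs^\alpha$ for all $x,s$.

**(M) Exponential mixing, up to a period.** There are $p\ge1$, $\theta\in(0,1)$ and a neighbourhood $U_0$ of $\Lambda$ such that, for Lipschitz $\varphi,\rho$ and $n\ge0$,
$$\Big|\frac1p\sum_{i=0}^{p-1}\int(\varphi\circ f^{n+i})\,\rho\,d\nu-\mu(\varphi)\nu(\rho)\Big|\le C\theta^n\|\varphi\|\|\rho\|.$$
This is required for $\nu=\mu$, and for $\nu=\operatorname{Leb}$ when $\rho$ is supported in $U_0$.

### The random field

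Fix a smooth $\psi:\mathbb R^d\to[0,1]$, supported in $(-1,1)^d$ and equal to 1 on $[-\frac12,\frac12]^d$. For $j\ge2$, the *sites of level $j$* are the points $z\in2^{-j}\mathbb Z^d/\mathbb Z^d$. Put $\psi_{j,z}(x)=\psi(2^j(x-z))$, and call $z$ *active at $x$* if $\psi_{j,z}(x)\ne0$. At most $2^d$ sites of a given level are active at any point.

Let $\zeta$ be a random vector with a Lipschitz density supported in $[-1,1]^d$, and let the $\omega_{j,z}$ be independent copies of $\zeta$. Define
$$G=\sum_{j\ge2}\sigma_j\sum_z\omega_{j,z}\psi_{j,z},\qquad \sigma_j=2^{-b(j)},\qquad b(j)=\begin{cases}(r+1)j,&r<\infty,\\ j^2,&r=\infty.\end{cases}\tag{2.2}$$
The series converges in $C^r$, uniformly in $\omega$. Hence the law of $G$ has compact support.

**Theorem C.** *Fix $r\in\{1,2,\dots,\infty\}$ and a scheme. There is a Borel set $\mathcal N\subset C^r(\mathbb T^d,\mathbb T^d)$, with $\mathbb P(f_0+G\in\mathcal N)=0$ for every $f_0$, that has the following property.*

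*Let $f\notin\mathcal N$ have a trapping region $K$, with attractor $\Lambda$ and measure $\mu$ satisfying (E), (F) and (M). Suppose the scheme is $\eta_0$-spreading, where $\eta_0>0$ depends only on $f$ and $\Lambda$. Then there are $C,\gamma>0$ such that every stationary measure $\mu_N$ of the discretisation with $\mu_N(K)=1$ satisfies*
$$W(\mu_N,\mu)\le C\,\mathcal E_\gamma(h_N).$$

From now on $h=h_N$ and $H=\lceil\log(1/h)\rceil$.

## 3. First visits behave like smooth noise

This section uses no assumption on the dynamics. Fix an integer $L\ge2$, and put $\ell_j=3\cdot2^{-j}$. For a path $(x_k)_{k\ge0}$, a time $k$ is

- *$j$-fresh* if $|x_k-x_i|>\ell_j$ for all $0\le i<k$;
- *$(j,t)$-isolated* if it is $j$-fresh and $|x_{k+i}-x_k|>\ell_j$ for $1\le i<t$.

Integers $j\ge2$, $t\ge1$ and $M$ are *admissible* if
$$\sigma_j\ge h^{1/2},\qquad L^t\le h^{-1/2},\qquad H^2\le M\le h^{-1/5}.$$
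We always write $T=M^5$.

Let $\chi_s(u)=\min(1,\max(0,2-u/s))$. Fix a set $\mathcal A_M$ of 1-Lipschitz functions $\mathbb T^d\to[0,1]$ that is $M^{-1/(2d)}$-dense among all such functions in the uniform norm. Rounding values on a grid shows that we can take $\#\mathcal A_M\le\exp(C\sqrt M\log M)$.

A *test* is a sequence of functions $\Phi_k(x_0,\dots,x_{k+t})$ of one of the following forms:

- **(T1)** $\max_{0\le i\le k}\chi_s(|x_{k+t}-x_i|)$;
- **(T2)** $\chi_s(|x_{k+t}-x_{k+i}|)$, for a fixed $1\le i<t$;
- **(T3)** $\frac1p\sum_{i=0}^{p-1}\varphi(x_{k+t-i})$, for fixed $1\le p\le t$ and $\varphi\in\mathcal A_M$.

Here $s\in[2h^{1/4},1]$ is a power of 2. Each $\Phi_k$ takes values in $[0,1]$ and is $h^{-1/4}$-Lipschitz for the maximum distance. Define its smoothly kicked version by
$$\Phi_k^*=\sup_{|w-x_{k+1}|\le2\sigma_j}\mathbb E_\zeta\,\Phi_k(x_0,\dots,x_k,Y,fY,\dots,f^{t-1}Y),\qquad Y=w+\sigma_j\zeta.$$
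A path is *$(f,A)$-regular* if, for all admissible $j,t,M$ and all tests,
$$\frac1T\sum_{\substack{0\le k<T\\ k\text{ is }(j,t)\text{-isolated}}}\Phi_k(x_0,\dots,x_{k+t})\ \le\ \frac1T\sum_{0\le k<T}\Phi_k^*+\frac{At}M.\tag{3.1}$$
Regularity depends only on the path up to time $2/h$.

**Proposition 3.1.** *Let $f=f_0+G$, and let $(X_k)$ be its discretisation, with $X_0\sim R_N$ independent of $G$. For all large $N$, uniformly in $f_0$,*
$$\mathbb P\big(\operatorname{Lip}f\le L\text{ and }(X_k)\text{ is not }(f,2^{d+2})\text{-regular}\big)\le e^{-H^2/4}.$$
*The probability is over both $G$ and the chain.*

*Proof.* Fix admissible $j,t,M$ and a test. Give the sites of level $j$ independent uniform colours from $\{1,\dots,M\}$, independently of $G$ and the chain. Let $z_k$ be the site nearest to $X_k$, with a fixed rule for ties. Then $\psi_{j,z_k}(X_k)=1$.

*A martingale for each colour.* Fix a colour $\iota$. Let $g$ be $f$ with the level-$j$ terms of colour $\iota$ deleted. A site of colour $\iota$ is *revealed at time $k$* if it is active at one of $X_0,\dots,X_{k-1}$. Let $\mathcal F_k$ be generated by the colouring, all undeleted coefficients, the points $X_0,\dots,X_k$, and the coefficients of the revealed sites.

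Given $\mathcal F_k$, the unrevealed coefficients are independent copies of $\zeta$. This follows by induction. To pass from $\mathcal F_k$ to $\mathcal F_{k+1}$, we reveal the $\mathcal F_k$-measurable set of sites active at $X_k$. That determines $f(X_k)$, and $X_{k+1}$ is then drawn using independent randomness.

Call $k$ an *$\iota$-trial* if $z_k$ has colour $\iota$, is unrevealed at time $k$, and is the only site of colour $\iota$ active at $X_k$. This event belongs to $\mathcal F_k$, and on it
$$f(X_k)=g(X_k)+\sigma_j\omega_{j,z_k}.$$
Define
$$\Psi_k(y)=\Phi_k(X_0,\dots,X_k,y,fy,\dots,f^{t-1}y)\cdot\mathbf 1\{\text{no site of colour }\iota\text{ is active at }f^iy,\ 0\le i\le t-2\}.$$
The orbits of $y$ under $f$ and $g$ agree up to and including the first point at which a site of colour $\iota$ is active. So $\Psi_k$ is unchanged if $f$ is replaced by $g$, and it is an $\mathcal F_k$-measurable function. Therefore
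$$\Delta_k^\iota=\mathbf 1\{k\text{ is an }\iota\text{-trial}\}\Big(\Psi_k(f(X_k))-\mathbb E_\zeta\Psi_k\big(g(X_k)+\sigma_j\zeta\big)\Big)$$
is $\mathcal F_{k+1}$-measurable, has conditional mean zero given $\mathcal F_k$, and satisfies $|\Delta_k^\iota|\le1$. By Azuma's inequality,
$$\mathbb P\Big(\sum_{k<T}\Delta_k^\iota>M^3\text{ for some }\iota\Big)\le Me^{-M/2}.\tag{3.2}$$
On a trial, $|g(X_k)-X_{k+1}|\le\sigma_j+h\le2\sigma_j$. Dropping the indicator from $\Psi_k$ shows that the subtracted expectation is at most $\Phi_k^*$.

*Most isolated times are trials.* Assume $\operatorname{Lip}f\le L$, and let $k$ be $(j,t)$-isolated. The site $z_k$ is active only within distance $\frac32\cdot2^{-j}$ of $X_k$, so it is not active at $X_0,\dots,X_{k-1}$. For $1\le i<t$, (2.1) gives
$$|f^iX_k-X_k|>\ell_j-h^{1/2}\ge2\cdot2^{-j},$$
so it is not active at these points $f^iX_k$ either.

Call $k$ *spoiled* if some site other than $z_k$, with the same colour as $z_k$, is active at one of $X_k,fX_k,\dots,f^{t-1}X_k$. An isolated, unspoiled time is a trial for the colour of $z_k$. For that colour, (2.1) gives
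$$\Psi_k(f(X_k))\ge\Phi_k(X_0,\dots,X_{k+t})-h^{1/4}.$$

Given $G$ and the path, each time is spoiled with probability at most $2^dt/M$. So, with conditional probability at least $1/2$, at most $2^{d+1}tT/M$ times $k<T$ are spoiled. Suppose this happens and the event in (3.2) does not. Each time is a trial for at most one colour. Summing over colours gives (3.1) with error at most
$$\frac{M^4}T+h^{1/4}+\frac{2^{d+1}t}M\le\frac{2^{d+2}t}M.$$
The validity of (3.1) does not depend on the colouring. Hence the probability that $\operatorname{Lip}f\le L$ and (3.1) fails is at most $2Me^{-M/2}$.

For each $M$ there are at most $CH^4\exp(C\sqrt M\log M)$ choices of $j$, $t$ and the test. Summing over these and over $M\ge H^2$ proves the proposition. ∎

**The exceptional set.** Let $\mathcal N$ be the set of $f$ for which there is an integer $L\ge\max(2,\operatorname{Lip}f)$ such that, for infinitely many $N$, the chain started from $R_N$ fails to be $(f,2^{d+2})$-regular with probability greater than $e^{-H^2/8}$. Regularity is a jointly Borel condition on the map and the path, so $\mathcal N$ is Borel. By (S1), $\sum_Ne^{-H^2/8}<\infty$. Markov's inequality and the Borel–Cantelli lemma now give $\mathbb P(f_0+G\in\mathcal N)=0$ for every $f_0$.

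By (S1), every stationary measure is at most $h^{-a}R_N$. Since $h^{-a}e^{-H^2/8}\le h$ for large $N$, we obtain the following.

**Corollary 3.2.** *Let $f\notin\mathcal N$ and $L\ge\max(2,\operatorname{Lip}f)$. For large $N$, every stationary discretisation of $f$ is $(f,2^{d+2})$-regular with probability at least $1-h$.*

## 4. Three estimates for a fixed map

Fix $f,K,\Lambda,\mu$ satisfying (E), (F) and (M), and an integer $L\ge\max(2,\operatorname{Lip}f)$.

For any neighbourhood $U$ of $\Lambda$ and all large $N$, every stationary measure carried by $K$ is carried by $U$. Indeed, $f^n(K)\subset\operatorname{int}U$ for some $n$, and $|X_n-f^nX_0|\le L^nh$.

### Smoothly kicked orbits rarely return

**Lemma 4.1.** *There are $\beta\in(0,1]$ and $D_0\ge2$ with the following property. Let $Y$ have a Lipschitz density $\rho$ supported in $U_0$, let $0<s<1/2$, and let $t\ge D_0\log(\|\rho\|/s)$. Then:*

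*(a) $\mathbb P(|f^tY-x|\le s)\le Cs^\beta$ for every $x$;*

*(b) $\mathbb P(|f^tY-f^iY|\le s)\le Cs^\beta$ if $0\le i<t$ and $\min(i,t-i)\le t/D_0$.*

*Proof.* For nonnegative $\varphi,\rho$, hypothesis (M) gives
$$\int(\varphi\circ f^n)\rho\,d\nu\le p\,\mu(\varphi)\nu(\rho)+C\theta^n\|\varphi\|\|\rho\|.\tag{4.1}$$
Choose $D_0\ge2$ with $L^{1/D_0}\le\theta^{-1/4}$ and $\theta^{D_0/4}\le e^{-(d+3)}$. A probability density has $\|\rho\|\ge1$, so the assumption on $t$ implies
$$\theta^{t/2}L^{t/D_0}\|\rho\|\,s^{-d-2}\le s.\tag{4.2}$$
Part (a) follows from (F), (4.1) and (4.2), with $\varphi=\chi_s(|\cdot-x|)$.

For (b), take a partition of unity $(\xi_l)$ of $O(s^{-d})$ functions, with $\xi_l$ supported in a ball $B(x_l,s)$ and $\|\xi_l\|\le C/s$. Then
$$\mathbf 1\{|x-x'|\le s\}\le\sum_l\xi_l(x)\,\chi_{2s}(|x'-x_l|).$$
Applying (4.1) to each $\rho\cdot(\xi_l\circ f^i)$ gives, for every $s\in(0,1)$ and all $i,t\ge0$,
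$$\int\mathbf 1\{|f^ty-f^iy|\le s\}\,\rho\,d\nu\le Cs^\alpha\nu(\rho)+C\theta^tL^i\|\rho\|s^{-d-2}.\tag{4.3}$$
Together with (4.2), this proves (b) when $i\le t/D_0$.

Let $\mathcal R_q(s)=\{y:|f^qy-y|\le s\}$. We claim that $\mu(\mathcal R_q(s))\le Cs^\beta$ for all $q\ge1$ and $s\in(0,1)$. Put $q_0=\lfloor\log(1/s)/(4\log L)\rfloor$. If $q\ge q_0$, set $q'=q$. Otherwise choose a multiple $q'$ of $q$ in $[q_0,2q_0]$. In that case each $y\in\mathcal R_q(s)$ satisfies $|f^{q'}y-y|\le L^{q'}s\le s^{1/2}$.

In both cases $\mathcal R_q(s)\subset\mathcal R_{q'}(s^\epsilon)$ for $0<\epsilon\le1/2$. Using (4.3) with $\nu=\mu$, $\rho=1$ and $i=0$, we get
$$\mu(\mathcal R_q(s))\le Cs^{\epsilon\alpha}+C\theta^{q_0}s^{-\epsilon(d+2)}.$$
A small fixed $\epsilon$ proves the claim, for some $\beta\le\min(\alpha,1)$.

Finally, let $q=t-i\le t/D_0$. The function $\varphi(y)=\chi_s(|f^qy-y|)$ has $\mu(\varphi)\le Cs^\beta$ and $\|\varphi\|\le CL^q/s$. Apply (4.1) at time $i\ge t/2$ and use (4.2). ∎

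### The chain cannot follow a prescribed path

This is the only place where (E) and (S2) are used.

**Lemma 4.2.** *There are a neighbourhood $U$ of $\Lambda$ and numbers $\delta,\eta_0>0$, depending only on $f$ and $\Lambda$, with the following property. If the scheme is $\eta_0$-spreading and $N$ is large, then for all $x\in U$, all $n$ and all points $y_1,\dots,y_n$,*
$$\mathbb P_x\big(X_k\in U\cap B(y_k,\delta)\text{ for }1\le k\le n\big)\le h^{-C}e^{-cn}.$$

*Proof.* Extend $V$ continuously to $\mathbb T^d$ and scale it so that $|V_x(v)|\le|v|^2$. There are $U$ and $\delta,\epsilon_0\in(0,1/8)$ such that
$$V_y(y'-y)\ge(1+\epsilon_0)V_x(x'-x)\tag{4.4}$$
whenever
$$x\in U,\quad |x'-x|\le2\delta,\quad V_x(x'-x)\ge0,\quad |y-fx|\le\epsilon_0|x'-x|,\quad |y'-fx'|\le\epsilon_0|x'-x|.$$
Otherwise, shrink $U$ to $\Lambda$, let $\delta,\epsilon_0\to0$, and take a limit of $x$ and of $(x'-x)/|x'-x|$. This contradicts (E).

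Shrinking $U$, we may assume that $\max_{|v|=1}V_y(v)\ge c_0>0$ on a fixed neighbourhood of $f(\overline U)$.

Suppose $X_k=x\in U$. Take the point $y^*$ of (S2) for $y=f(x)$; it lies within $2h$ of $y$. Choose a unit vector $v$ with $V_{y^*}(v)\ge c_0$. For $e\in\{0,1\}$, let $E_e$ be the event
$$X_{k+1}\in B(y^*+e\kappa hv,\ \eta_0\kappa h),\qquad X_{i+1}\in B(fX_i,\ \eta_0\kappa h)\quad(k<i<k+k_0).$$
Here $k_0$ is a constant with $(1+\epsilon_0)^{k_0-1}c_0\kappa^2/2\ge\epsilon_0^{-2}$. Each event has probability at least $c_*^{k_0}$.

Say that a path *survives* if it lies in $U\cap B(y_i,\delta)$ for $k<i\le n$. Suppose there are surviving $h$-pseudo-orbits $(x_i)$ obeying $E_0$ and $(x_i')$ obeying $E_1$. Put $v_i=V_{x_i}(x_i'-x_i)$, so that
$$v_i\le|x_i'-x_i|^2\le4\delta^2.$$
If $\eta_0$ is small compared with $c_0$ and $N$ is large, then $v_{k+1}\ge c_0\kappa^2h^2/2$. If also $\eta_0\le\epsilon_0\sqrt{c_0/2}$, then (4.4) applies at each step up to time $k+k_0$, and gives $v_{k+k_0}\ge(h/\epsilon_0)^2$. From then on (4.4) applies to arbitrary errors of size $h$. So $v_i$ grows exponentially, which is impossible if $n-k\ge CH$.

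Thus, for $k\le n-CH$, one of $E_0,E_1$ excludes survival. Let $u_k$ be the supremum over $x\in U$ of the probability of survival given $X_k=x$. The Markov property gives $u_k\le(1-c_*^{k_0})u_{k+k_0}$ for these $k$. Iterating proves the lemma. ∎

From now on the scheme is $\eta_0$-spreading, and $(X_k)$ is a stationary chain carried by $K$.

### A positive fraction of times are fresh

**Lemma 4.3.** *There is $\varepsilon\in(0,1)$ with the following property for large $N$. Let $H^6\le2^j\le1/h$ and $T\le2^{\varepsilon j}$. With probability at least $1-h$, every interval of $H^2$ consecutive times in $[1,T)$ contains at least $\varepsilon H^2$ times that are $j$-fresh.*

*Proof.* Fix such an interval $I$ and condition on the path before $I$. Fix a $\delta/2$-net of $\mathbb T^d$ with $n_\delta$ points, and put $m=\lfloor j/(2\log_2L)\rfloor$. Encode the path on $I$ from left to right:

- At a $j$-fresh time $k$, record a net point within $\delta/2$ of $X_k$, and advance one step.
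- At any other time $k$, record an offset $q\in[1,k]$ with $|X_k-X_{k-q}|\le\ell_j$. Advance $m$ steps, stopping at the end of $I$ if necessary.

The record and the earlier path determine a sequence $(y_k)$. Before $I$, set $y_k=X_k$. For an entry of the first kind, let $y_k$ be the net point. For an entry of the second kind, set $y_{k+i}=y_{k+i-q}$ successively for $0\le i<m$.

In the second case, (2.1) gives
$$|X_{k+i}-X_{k+i-q}|\le5\cdot2^{-j/2}\le5H^{-3}.$$
By induction along $I$, we have $|X_k-y_k|\le\delta/2+5/H\le\delta$ for all $k\in I$.

Suppose $I$ has fewer than $\varepsilon H^2$ fresh times. Then the record has fewer than $\varepsilon H^2$ entries of the first kind and at most $2H^2/m$ of the second. For large $N$, the number of such records is at most
$$2(2n_\delta)^{\varepsilon H^2}(2T)^{2H^2/m}\le e^{C_1\varepsilon H^2},$$
where $C_1$ does not depend on $\varepsilon$. By Lemma 4.2, each record occurs with probability at most $h^{-C}e^{-cH^2}$. Choose $\varepsilon$ with $C_1\varepsilon\le c/2$, and sum over the records and the at most $1/h$ intervals. ∎

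## 5. Proof of Theorem C

By Corollary 3.2, it suffices to prove the following.

**Proposition 5.1.** *In the setting of Section 4, suppose the chain with stationary law $\mu_N$ is $(f,2^{d+3})$-regular with probability at least $1-Ch$. Then $W(\mu_N,\mu)\le C'\mathcal E_\gamma(h)$, with $C',\gamma>0$ independent of $N$ and $\mu_N$.*

*Proof.* We may assume that $N$ is large.

**Parameters.** Put $\tau=(2^d+\frac12)/(2^d+1)<1$. Fix integers $J$ and $D$ with
$$2\tau^J<\varepsilon,\qquad D\ge\max\big((d+4)D_0,\ 2^{d+2}\log_2L\big).$$
Given $j_1$, define levels $j_1<\dots<j_J$ and times by
$$j_{i+1}=D^2b(j_i),\qquad t_i=Db(j_i),\qquad n_0=t_J,\qquad n_1=D^2n_0,\qquad n=3Dn_1.$$
Choose $j_1$ as large as possible subject to $L^n\le h^{-1/2}$. Then $n\le H$, and
$$j_1\ge cH\quad(r<\infty),\qquad j_1\ge cH^{2^{-J}}\quad(r=\infty).\tag{5.1}$$
In particular, $2^{j_1}$ eventually exceeds every power of $H$. Set
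$$s=2^{-\lfloor j_1/2\rfloor},\qquad M=\lfloor2^{\gamma_0j_1}\rfloor,\qquad T=M^5,\qquad \gamma_0=\min(\varepsilon/5,\ \beta/12).$$
For large $N$, the triples $(j_i,t,M)$ with $t\le n$ are admissible, $s$ is allowed in the tests, and
$$T\le2^{\varepsilon j_1},\qquad Ts^\beta\le C/M,\qquad n\ell_{j_1}\le s.\tag{5.2}$$

Fix a path that is regular and satisfies the conclusion of Lemma 4.3 for $j=j_1$. Such paths have probability at least $1-Ch$. Call a time *good* if it is $(j_i,t_i)$-isolated for some $i\le J$.

**Step 1. Every interval of $2H^2$ times in $[0,T)$ contains a good time.**

Suppose an interval $I$ of this length contains none. Put $w_i=2^{d+1}t_i$.

Let $I'\subset I$ be an interval of at least $w_i$ times, of which $F$ are $j_i$-fresh. Each of these fresh times $k$ has a return: a time $k'\in(k,k+t_i)$ with $|X_{k'}-X_k|\le\ell_{j_i}$. The time $k'$ is not $j_i$-fresh. Positions at fresh times are more than $\ell_{j_i}$ apart, so one $k'$ serves at most $2^d$ times $k$. Thus $F\le2^d(|I'|-F+t_i)$, which gives
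$$F\le\tau|I'|.\tag{5.3}$$

Let $S_1$ be the set of $j_1$-fresh times in the second half of $I$, and put
$$S_{i+1}=\bigcup_{k\in S_i}[k-w_i,k]\qquad(1\le i\le J).$$
These sets lie in $I$, because $\sum_iw_i\le H^2$.

For $i\le J$, every time in $S_i$ is $j_i$-fresh. To prove this by induction, let $i<J$, $k\in S_i$ and $0\le q\le w_i$. If $|X_{k-q}-X_{k'}|\le\ell_{j_{i+1}}$ for some $k'<k-q$, then (2.1) and the choice of $D$ give
$$|X_k-X_{k'+q}|\le5L^{w_i}2^{-j_{i+1}}\le\ell_{j_i}.$$
This contradicts the freshness of $k$.

Now apply (5.3) to each maximal interval of $S_{i+1}$. We get $|S_i|\le\tau|S_{i+1}|$. Hence $\varepsilon H^2\le|S_1|\le2\tau^JH^2$, contrary to the choice of $J$.

**Step 2. Good times rarely lead to close returns.**

Call $k<T$ *exceptional* if, for some $i\le J$ and $t\in[t_i,n]$, it is $(j_i,t)$-isolated and $|X_{k+t}-X_v|\le s$ for some $v$ satisfying one of the following:

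- $0\le v\le k$;
- $v=k+q$, with $1\le q<t$ and $\min(q,t-q)\le t/D$.

These events are detected by the tests (T1) and (T2).

At level $j=j_i$, the density $\rho$ of the variable $Y$ in $\Phi_k^*$ is supported in $B(X_{k+1},3\sigma_j)\subset U_0$, and $\|\rho\|\le C\sigma_j^{-d-1}$. So $\log(\|\rho\|/s)\le(d+3)b(j)$. By the choice of $D$, Lemma 4.1 applies at time $t-1$ with radius $2s$. For each of these tests it gives
$$\Phi_k^*\le CTs^\beta\le C/M.$$
There are at most $Jn^2$ such tests. By (3.1),
$$\#\{\text{exceptional times}\}\le CH^3T/M.\tag{5.4}$$

Let $k<T$ be good and not exceptional, say $(j_i,t_i)$-isolated. If $k$ is $(j_i,t)$-isolated with $t_i\le t\le n$, then $|X_{k+t}-X_k|>s\ge\ell_{j_i}$, so it is $(j_i,t+1)$-isolated. By induction it is $(j_i,n)$-isolated. Therefore:

> **(P)** Let $k<T$ be good and not exceptional, let $k+n_0\le u\le k+n$, and let $0\le v<u$. If $|X_u-X_v|\le s$, then both $v-k$ and $u-v$ exceed $(u-k)/D$.

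**Step 3. If $k<T$ is good and not exceptional, then $(k,k+n_1]$ contains a good time.**

Start at $u=k+n_1$. While the current time is not $j_J$-fresh, jump to an earlier time whose position is within $\ell_{j_J}$ of the current one. By (5.2), during the first $n_1$ jumps the position stays within $s$ of $X_u$. By (P), every time so reached exceeds $k+Dn_0$. So the procedure stops at a $j_J$-fresh time $k'\in(k+Dn_0,k+n_1]$.

If $k'<u'<k'+n_0$, then $u'-k'<n_0<(u'-k)/D$. By (P), $|X_{u'}-X_{k'}|>s$. Hence $k'$ is $(j_J,t_J)$-isolated.

**Step 4. Nearly all times are isolated.**

Let $3H^2\le u<T$, and suppose $[u-3H^2,u]$ contains no exceptional time. By Steps 1 and 3, every interval of $n_1$ times in $[u-H^2,u]$ contains a good time. Choose good times $k,k'$ with
$$n_1\le u-k\le2n_1,\qquad 2Dn_1\le u-k'\le3Dn_1.$$
Suppose $|X_u-X_v|\le s$ for some $v<u$. Property (P) for $k$ gives $v>k$, so $u-v<2n_1$. Property (P) for $k'$ gives $u-v>2n_1$. This contradiction shows that $u$ is $j_J$-fresh.

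By (5.4), all but $CH^5T/M$ times in $[0,T)$ are therefore $j_J$-fresh. A time $k$ is $(j_J,n)$-isolated whenever $k,\dots,k+n-1$ are all $j_J$-fresh. So all but $CH^6T/M$ times $k<T$ are $(j_J,n)$-isolated.

**Step 5. Conclusion.**

Apply (3.1) with $j=j_J$, $t=n$ and the test (T3), where $p$ is the period in (M). By (M) and the choice of $D_0$,
$$\Phi_k^*\le\mu(\varphi)+C\theta^n\sigma_{j_J}^{-d-1}\le\mu(\varphi)+C/M.$$
With Step 4, this gives, for every $\varphi\in\mathcal A_M$,
$$\frac1T\sum_{k<T}\frac1p\sum_{i=0}^{p-1}\varphi(X_{k+n-i})\le\mu(\varphi)+\frac{CH^6}M.$$
This holds with probability at least $1-Ch$. The left side lies in $[0,1]$ and, by stationarity, has expectation $\mu_N(\varphi)$. Thus
$$\mu_N(\varphi)-\mu(\varphi)\le CH^6/M.$$
Every 1-Lipschitz function on $\mathbb T^d$ takes values in $[0,1]$ after adding a constant. By Kantorovich duality and the choice of $\mathcal A_M$,
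$$W(\mu_N,\mu)\le CH^6/M+2M^{-1/(2d)}\le CM^{-1/(2d)}.$$
The proposition now follows from (5.1). ∎

## 6. Proof of Theorem A

We use the following classical facts about a hyperbolic attractor of a $C^2$ diffeomorphism and its SRB measure $\mu$.

**(i)** There is a continuous adapted Riemannian norm $|\cdot|_x$ in which $Df$ strictly expands $E^u$ and strictly contracts $E^s$. The attractor is a disjoint union of $p$ cyclically permuted pieces, each a topologically mixing attractor for $f^p$. The measure $\mu$ is the average of their SRB measures [Bo, R].

**(ii)** For a small fixed $\epsilon$, all $x\in\Lambda$ and all $n$,
$$\mu\{y:|f^iy-f^ix|\le\epsilon\text{ for }0\le i\le n\}\le C\big|\det Df^n(x)|_{E^u}\big|^{-1}.$$
This is the Gibbs property [Bo].

**(iii)** For a mixing attractor, (M) holds with $p=1$. For $\nu=\mu$ this is exponential decay of correlations [Bo, R, GL]. For $\nu=\operatorname{Leb}$ it is exponential convergence of Hölder densities near the attractor to $\mu$; see [V, Chapter 4], and [BT] for the spectral approach.

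By (i), the forms $V_x(v)=|v^u|_x^2-|v^s|_x^2$ satisfy (E). The set in (ii) contains $B(x,\epsilon L^{-n})$, which gives (F). Applying (iii) to $f^p$ on each piece and averaging over a period gives (M).

**Parts 1 and 2.** Apply Theorem C to Ulam's scheme and to the countably many sampled schemes, with $m_0=\lceil1/\eta_0\rceil$. For a sampled scheme, spreading the mass of each cube uniformly changes the measure by at most $1/N$ in $W$.

**Part 3.** Here $h=1/N$. Let $L\ge2$ be an integer bounding the Lipschitz constants of all $f_u+G$. For each $N$, take an $h^3$-net of $[0,1]^k$ with $O(h^{-3k})$ points. We have $\sum_Nh^{-3k}e^{-H^2/8}<\infty$. So Proposition 3.1, Markov's inequality and Borel–Cantelli give the following almost surely.

> For all large $N$, all net points $u'$ and all initial laws bounded by $h^{-a}R_N$, the discretisation of $g=f_{u'}+G$ is $(g,2^{d+2})$-regular with probability at least $1-h$.

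Fix such a $G$ and any $u$. Let $\mu_N$ be an Ulam measure of $f=f_u+G$, carried by the trapping region of a hyperbolic attractor. Choose a net point with $\sup|f-g|\le Ch^3$. Start the chains of $f$ and $g$ at the same point with law $\mu_N$, and couple them by using the same uniform position within each cell.

The chains can first separate only when $f(X_i)$ is within $Ch^3$ of a grid hyperplane. Given its cell, $X_i$ is uniform on that cell, which lies in a fixed compact neighbourhood where $f$ is a diffeomorphism. So this event has probability at most $Ch^2$ at each step. The chains therefore agree up to time $2/h$ with probability at least $1-Ch$.

For admissible $t$ and $i\le t$, we have $\sup|f^i-g^i|\le CL^ih^3\le h^{1/2}$. Hence replacing $g$ by $f$ changes each $\Phi_k^*$ by at most $h^{1/4}\le1/M$. The stationary chain of $f$ is thus $(f,2^{d+3})$-regular with probability at least $1-Ch$, and Proposition 5.1 applies. ∎

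## 7. Proof of Theorem B

Let $\lambda=10^{-3}$ and $S(u)=\sin(2\pi u)/(2\pi)$. Define $f(x,y,z_1,z_2)=(x',y',z_1',z_2')$ on $\mathbb T^4$ by
$$\begin{aligned}x'&=2x+2y,&\qquad z_1'&=\lambda S(z_1)+\tfrac1{20}\cos2\pi x,\\ y'&=2x+2y-\lambda S(x-y),&\qquad z_2'&=\lambda S(z_2)+\tfrac1{20}\sin2\pi x.\end{aligned}$$

**The attractor.** With $w=x-y$, we have $w'=\lambda S(w)$ and $x'=4x-2w$. The whole torus is mapped into the interior of
$$K=\{|w|,|z_1|,|z_2|\le1/10\}.$$

The map is injective on $K$. The value $w'$ determines $w$, and then $x'$ determines $x$ modulo $1/4$. The four candidates for $x$ give points $\frac1{20}(\cos2\pi x,\sin2\pi x)$ at mutual distance at least $1/20$, while each term $\lambda S(z_i)$ has size at most $\lambda/10$. So $z'$ determines $x$, and then $z$.

In the coordinates $(w,x,z_1,z_2)$, the derivative is triangular with diagonal entries
$$\lambda\cos2\pi w,\qquad4,\qquad\lambda\cos2\pi z_1,\qquad\lambda\cos2\pi z_2.$$
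These do not vanish on $K$, so $f|_K$ is an embedding. The attractor lies in $\{w=0\}$, where $f$ is a Smale–Williams solenoid map over $x\mapsto4x$. Along the attractor, the $z$-directions and the vector $(1,2/(4-\lambda),0,0)$ span an invariant, uniformly contracted bundle, and the quotient is expanded by 4. So the attractor is hyperbolic and mixing.

The $x$-marginal of its SRB measure $\mu$ is absolutely continuous and invariant under $x\mapsto4x$. It is therefore Lebesgue measure.

**The Ulam chain.** Write $N=m4^n$ with $m\in\{1,2\}$ and $n\ge4$. Consider the stationary chain of any Ulam measure $\mu_N$. Write its first two coordinates as
$$x_k=(i_k+U_k)/N,\qquad y_k=(j_k+U_k')/N,$$
where $i_k,j_k\in\mathbb Z/N$ and the variables $U_k,U_k'$ are independent and uniform on $[0,1)$. Then
$$i_{k+1}\equiv2(i_k+j_k)+B_k\pmod N,\qquad B_k=\lfloor2U_k+2U_k'\rfloor.$$
The $B_k$ are independent and take the values $0,1,2,3$ with probabilities $\frac18,\frac38,\frac38,\frac18$. With $e(u)=e^{2\pi iu}$, this gives $|\mathbb E\,e(tB_k)|=|\cos\pi t|^3$.

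We have $|w_{k+1}|\le\lambda|w_k|+2/N$, so stationarity forces $|w_k|\le3/N$. The first two coordinates of $f(X_k)$ therefore differ by at most $3\lambda/N$. It follows that $j_{k+1}\equiv i_{k+1}+\delta_{k+1}$ with $\delta_{k+1}\in\{-1,0,1\}$. Moreover, $\delta_{k+1}\ne0$ only if $2U_k+2U_k'$ is within $3\lambda$ of an integer. Hence $\mathbb E|\delta_k|\le6\lambda$, and by stationarity this includes $k=0$.

Iterating $i_{k+1}\equiv4i_k+B_k+2\delta_k$ gives
$$\frac{i_n}{4^n}\equiv\sum_{k=1}^n4^{-k}(B_{k-1}+2\delta_{k-1})\pmod1.$$
Since $mx_n=(i_n+U_n)/4^n$, we obtain
$$\Big|\int e(mx)\,d\mu_N\Big|\ge\prod_{k=1}^\infty\cos^3\frac\pi{4^k}-8\pi\lambda-\frac{2\pi}{4^n}.$$
The inequality $\cos u\ge1-u^2/2$ gives
$$\prod_{k=1}^\infty\cos^3\frac\pi{4^k}\ge\Big(\frac{1-\pi^2/480}{\sqrt2}\Big)^3>0.33.$$
The two subtracted terms total less than $0.05$. So $|\int e(mx)\,d\mu_N|>1/4$, whereas $\int e(mx)\,d\mu=0$. Since $e(mx)$ is $4\pi$-Lipschitz, $W(\mu_N,\mu)\ge1/(16\pi)$. ∎

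## 8. What remains open

The counterexample is a solenoid. Whether Ulam's conjecture holds on the standard grid for *every* Anosov diffeomorphism remains open; Theorem A proves it for almost every one. The theorems do not certify a given individual map, and they do not address typical real-analytic maps. The exponent $\gamma$ is not optimised. The results concern stationary measures, and make no claim about the other eigenvalues of the Ulam matrix.
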